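# The number of faces of the integer hull of a large convex body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the convex hull of the integer points in a disc of radius $R$ has $c_\circ R^{2/3}+O(R^{2/3-\delta})$ vertices. This establishes a limit conjectured by Balog and Bárány. More generally, for every convex body $K\subset\mathbb R^d$, the number of $k$-faces of the integer hull of $RK$, divided by $R^{d(d-1)/(d+1)}$, tends to a universal multiple of the affine surface area of $K$. We also obtain asymptotic formulas for the missed volume and for the hyperbola.

## 1. Introduction

The *integer hull* of a convex set $C\subset\mathbb R^d$, $d\ge2$, is $I(C)=\operatorname{conv}(C\cap\mathbb Z^d)$. Write $f_k$ for the number of $k$-dimensional faces and $B^d$ for the unit ball, and put $\kappa=d(d-1)/(d+1)$.

### Previous results

Earlier work gives orders of magnitude and averages.

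* **The disc.** Balog and Bárány [4] proved $0.33R^{2/3}<f_0(I(RB^2))<5.55R^{2/3}$ for large $R$. Balog and Deshouillers [6] proved that the *average* of $R^{-2/3}f_0(I(RB^2))$ over a growing interval of radii tends to a constant $c_\circ=3.453\ldots$. Huxley [16] studied averages over translations. The existence of the limit itself is still stated as a conjecture in 2026 [5, §1].
* **Higher dimensions.** Bárány and Larman [10] proved that $f_k(I(RB^d))$ and the missed volume have order $R^\kappa$. Their method covers sufficiently smooth bodies. Bárány and Matoušek [11] found the order of the expected number of vertices for a body in random position.
* **The hyperbola.** Let $\mathcal H_N=\{(x,y):x>0,\ xy\ge N\}$. Balog and Bárány [5] proved $f_0(I(\mathcal H_N))\asymp N^{1/3}\log N$. The upper bound is due to Alcántara, Blanco, Criado and Santos [1].

### New results

We obtain asymptotic formulas in all three settings, without averaging.

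**Theorem 1.** *There is an absolute constant $\delta>0$ such that, for real $R\to\infty$,*
$$f_0(I(RB^2))=c_\circ R^{2/3}+O(R^{2/3-\delta}).$$

The boundary of a convex body $K$ has a Gauss curvature $\mathcal K$ almost everywhere. Let $\Omega_K$ be the measure $\mathcal K^{1/(d+1)}dS$ on $\partial K$. Its total mass $\Omega(K)$ is the *affine surface area*.

**Theorem 2.** *There are constants $c_{d,0},\dots,c_{d,d}>0$ with the following property. Let $K\subset\mathbb R^d$ be any convex body, and let $P_R=\operatorname{conv}(RK\cap(\mathbb Z^d+z))$. As $R\to\infty$, uniformly in $z\in\mathbb R^d$:*

*(a) for $0\le k\le d-1$,*
$$f_k(P_R)=\big(c_{d,k}\,\Omega(K)+o(1)\big)R^\kappa;$$

*(b) if $\partial K$ is $C^2$ with positive curvature, then*
$$\operatorname{vol}(RK\setminus P_R)=\big(c_{d,d}\,\Omega(K)+o(1)\big)R^\kappa.$$

The constants are defined in (7) below, and $c_{2,0}=c_\circ/2\pi$. Part (a) needs no smoothness. For $k=0$ it is the lattice analogue of Schütt's theorem on random polytopes [22]. Part (b) needs some hypothesis, as the cube shows.

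**Theorem 3.** *As $N\to\infty$,*
$$f_0(I(\mathcal H_N))\sim \frac{2^{1/3}c_\circ}{6\pi}\,N^{1/3}\log N.$$
*The constant equals $0.2308\ldots$.*

### Method

Balazard and Martin [3] passed from a known continuous average of smallest denominators to the corresponding discrete sum. They wrote the difference as a sum over Farey neighbours, and estimated the resulting sums of modular inverses by completion and Weil's bound.

Section 2 applies this idea to the disc. The new difficulty is that the modular inverse is coupled to the rapidly oscillating phase $R\sqrt{a^2+b^2}$. We remove this phase by differencing, which preserves the cancellation in Kloosterman sums (compare [15]).

Sections 3–5 treat general bodies in the language of random lattices, which Marklof [19] used for smallest denominators. Ratner's theorem replaces Weil's bound, following an idea of Elkies and McMullen [14]. A smallest-denominator estimate controls the exceptional parts of the boundary. The use of the flatness theorem comes from [10], and paraboloid scaling is familiar for random polytopes [13].

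## 2. The disc

Put $Q=R^{1/3}$ and $e(x)=e^{2\pi ix}$. A *Farey pair* is a pair $v,w\in\mathbb Z^2$ with $\det(v,w)=1$. Attach to it the parameters
$$t=\frac{|v|}Q,\qquad \theta=\frac{v\cdot w}{|v|^2},\qquad \alpha=R|v|\bmod1,\qquad \beta=R|v|\theta\bmod1.$$
If $v=(a,b)$ and $v^\perp=(-b,a)$, then
$$w=\theta v+v^\perp/|v|^2.\tag{1}$$
For fixed primitive $v$, the number $\theta$ runs once through a class $\theta(v)$ modulo $1$. For $b\ge1$, the second coordinate of (1) gives
$$\theta(v)\equiv\frac{\bar a}{b}-\frac{a}{b|v|^2}\pmod 1,\qquad\text{where } a\bar a\equiv1\pmod b.\tag{2}$$

### 2.1. A twisted Kloosterman sum

**Lemma 4.** *There is $\eta>0$ such that, if $V\le Q^{1+\eta}$ and $g,l$ are integers, not both zero, with $|g|,|l|\le Q^\eta$, then*
$$\sum_{v\text{ primitive},\ |v|\le V}e\big(gR|v|+l\theta(v)\big)\ll Q^{2-\eta}.$$

*Proof.* We take $\eta$ small. The constants in exponents $O(\eta)$ are absolute.

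The summand is invariant under rotation by a right angle, so we may restrict to $-b<a\le b$. By (2), replacing $\theta(v)$ by $\bar a/b$ costs $O(Q^\eta\log Q)$. The terms with $b\le Q^{1-\eta}$ contribute $O(Q^{2-2\eta})$. Only $O(Q^{7/8+\eta})$ values of $b$ have squarefull part exceeding $Q^{1/4}$, and we discard them too.

For the remaining $b$ and any interval $J\subset[-b,b]$, it suffices to prove
$$S_b:=\sum_{a\in J,\ (a,b)=1}e\big(\varphi(a)+l\bar a/b\big)\ll Q^{1-1/1600+O(\eta)},\tag{3}$$
where $\varphi(a)=gR\sqrt{a^2+b^2}$. We have
$$\varphi^{(5)}(a)=\frac{gR}{b^4}\cdot\frac{15x(3-4x^2)}{(1+x^2)^{9/2}},\qquad x=\frac ab,\qquad \frac R{b^4}=Q^{-1+O(\eta)}.\tag{4}$$

*Case $l=0$.* Discard the $a$ for which $a/b$ is within $Q^{-0.01}$ of $0$ or $\pm\sqrt3/2$. Detect coprimality by Möbius inversion over $r\mid b$, and estimate the terms with $r>Q^{0.01}$ trivially. These steps cost $Q^{0.99+O(\eta)}$.

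For each remaining $r$, we sum $e(\varphi(ra'))$ over $O(1)$ intervals of length at most $2b$. On them, the fifth derivative of the phase has absolute value between $\lambda$ and $O(Q^{0.01}\lambda)$, where
$$Q^{-1.01-O(\eta)}\ll\lambda\ll Q^{-0.96+O(\eta)}.$$
Van der Corput's fifth derivative test [24, Theorem 5.13] bounds each sum by
$$\ll (Q^{0.01})^{1/8}\,b\,\lambda^{1/30}+b^{7/8}\lambda^{-1/30}\ll Q^{0.97+O(\eta)}.$$
Summing over $r\mid b$ proves (3).

*Case $l\ne0$.* Let $u(a)$ be the summand of $S_b$, extended by zero. Put $\Delta_hu(a)=u(a+h)\overline{u(a)}$ and $H=\lfloor Q^{0.01}\rfloor$. Four applications of van der Corput's differencing inequality, with Cauchy–Schwarz, give
$$\Big|\frac{S_b}{b}\Big|^{16}\ll\frac1H+\frac1{H^4}\sum_{h\in\{1,\dots,H\}^4}\Big|\frac1b\sum_a\Delta_{h_1}\cdots\Delta_{h_4}u(a)\Big|.\tag{5}$$

The inner sum is a sum of $e(\varphi_h(a))K_h(a)$ over a subinterval of $J$. Here $\varphi_h$ is the fourfold difference of $\varphi$. By (4), its total variation is $\ll H^4Q^{O(\eta)}$. The other factor is
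$$K_h(a)=e\Big(\frac lb\sum_{\omega\in\{0,1\}^4}(-1)^{\omega_1+\dots+\omega_4}\,\overline{a+\omega\cdot h}\Big),$$
interpreted as zero unless all the inverses modulo $b$ exist.

For an integer $m$, the complete sum $\sum_{a\bmod b}K_h(a)e(ma/b)$ factors over the prime powers dividing $b$. Let $b_1$ be the product of the primes that divide $b$ exactly once and do not divide $l\prod_{\omega\ne0}(\omega\cdot h)$. Then
$$b_1\ge bQ^{-1/4-\eta}(4H)^{-15}\gg Q^{0.6-2\eta}.$$
For $p\mid b_1$, the phase of the local factor is a rational function over $\mathbb F_p$ of bounded degree with a simple pole at $0$. Weil's bound for such functions (see [20]) shows that the factor is $O(\sqrt p)$. Estimating the other factors trivially, the complete sum is
$$\ll Q^\eta\, b\,b_1^{-1/2}\ll Q^{0.7+O(\eta)}.$$

Completion gives the same bound, up to a logarithm, for sums of $K_h$ over subintervals of $J$. By partial summation, the sum over $a$ in (5) is $\ll Q^{0.74+O(\eta)}$. Thus (5) is $O(1/H)$, which proves (3). ∎

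Using the trivial bound when $B>Q^\eta$, we deduce that the sum in Lemma 4 is $O(B^3Q^{2-\eta})$ whenever $B\ge2$, $V\le BQ$ and $0<\max(|g|,|l|)\le B$.

### 2.2. Equidistribution of the four parameters

A function $F$ on $(0,\infty)\times\mathbb R\times(\mathbb R/\mathbb Z)^2$ has *complexity at most* $B\ge2$ if it is bounded by $B$, is $B$-Lipschitz, and is supported in $B^{-1}\le t\le B$, $|\theta|\le B$.

**Proposition 5.** *There is an absolute $\delta_0>0$ such that, for such $F$,*
$$\sum_{(v,w)}F(t,\theta,\alpha,\beta)=\frac{12}{\pi}Q^2\int F\,t\,dt\,d\theta\,d\alpha\,d\beta+O\big(B^{O(1)}Q^{2-\delta_0}\big),$$
*where the sum is over all Farey pairs.*

*Proof.* The sum has $O(B^3Q^2)$ nonzero terms, so we may assume $B\le Q$. In each step it suffices to obtain, for some absolute $\delta_1>0$ and all $0<\varepsilon<1$, an error
$$\ll B^{O(1)}\varepsilon Q^2+(B/\varepsilon)^{O(1)}Q^{2-\delta_1}.\tag{6}$$
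We then take $\varepsilon$ to be a small negative power of $Q$.

*Step 1: $F=F_0(t,\theta)e(g\alpha)$ with $|g|\le B$.* Summation over $w$ periodizes $F_0$ in $\theta$. Replace the periodization by its Fejér mean of order $\lceil\varepsilon^{-2}\rceil$. The uniform error is $O(B^{O(1)}\varepsilon)$.

The frequencies $(g,l)\ne(0,0)$ are handled by Lemma 4 and partial summation in $|v|$. The frequency $(0,0)$ gives the main term, since there are $6V^2/\pi+O(V\log(V+2))$ primitive vectors of length at most $V$.

*Step 2: $F=F_0(t,\theta)e(k_1\alpha+k_2\beta)$ with $|k_i|\le B$ and $k_2\ne0$.* Write $(k_1,k_2)=g(p,q)$ with $p,q$ coprime. Choose integers $p',q'=O(B)$ with $pq'-qp'=1$. The map
$$(v,w)\mapsto(v',w')=(pv+qw,\ p'v+q'w)$$
permutes the Farey pairs. Viewing vectors as complex numbers, put $\zeta=w/v=\theta+i(Qt)^{-2}$. The parameters of the new pair satisfy
$$t'=t|p+q\zeta|,\qquad \zeta'=\frac{p'+q'\zeta}{p+q\zeta}.$$
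This is a diffeomorphism in $(t,\theta)$. Its inverse has the same form, with denominator $q'-q\zeta'=(p+q\zeta)^{-1}$.

Use a Lipschitz partition of unity to split $F_0$ into three parts, supported in $|p+q\theta|\le2\varepsilon$ and in $\pm(p+q\theta)\ge\varepsilon$. The first part contributes at most (6), by Step 1 applied to its absolute value.

On the other two parts,
$$k_1\alpha+k_2\beta\equiv gR|v|(p+q\theta)=\pm g\Big(R|v'|-\frac{q^2}{t^3(|p+q\zeta|+|p+q\theta|)}\Big)\pmod1.$$
There $\varepsilon\le|p+q\zeta|\ll B^2$. Hence the last fraction, the change of variables and its inverse all have derivatives bounded by $(B/\varepsilon)^{O(1)}$. Each of these two sums therefore has the form
$$\sum_{(v',w')}F_1(t',\theta')\,e(\pm gR|v'|),$$
with $F_1$ of complexity $(B/\varepsilon)^{O(1)}$. Since $g\ne0$, Step 1 bounds it by (6).

*Step 3: general $F$.* Replace $F$ by its Fejér mean of order $\lceil\varepsilon^{-2}\rceil$ in $(\alpha,\beta)$, and apply Steps 1 and 2 to each term. ∎

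### 2.3. Proof of Theorem 1

We count edges by their primitive outer normals, as in [4, 6]. Each primitive $v$ belongs to exactly one Farey pair $(v,w)$ with $0\le\theta<1$. Represent $\alpha$ in $[0,1)$.

The map $x\mapsto(m,k)=(v\cdot x,w\cdot x)$ permutes $\mathbb Z^2$. By (1), it takes the disc to
$$|k-\theta m|\le|v|^{-2}\sqrt{R^2|v|^2-m^2}.$$
Consider the rows $m=\lfloor R|v|\rfloor-j$ for $j=0,1,\dots$, and put $y_j=\alpha+j$. Up to an integer shift, row $j$ consists of the integers in the interval with centre $\beta-\theta y_j$ and half-length
$$\sqrt{2y_j/t^3-y_j^2/|v|^4}.$$
The vector $v$ is an outer edge normal exactly when the first nonempty row has at least two points.

Let $I_j$ be the interval with the same centre and half-length $\sqrt{2y_j/t^3}$. Its endpoints differ from the true ones by at most $y_j/|v|^2$. Put $\chi(t,\theta,\alpha,\beta)=1$ if the first $I_j$ containing an integer contains at least two, and $\chi=0$ otherwise.

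Fix an integer $S$ with $2\le S\le Q^{1/10}$. There are $O(Q^2/S^2)$ vectors $v$ with $t<1/S$. An edge with normal $v$ has length at least $|v|$, and the perimeter is at most $2\pi R$. So at most $2\pi Q^2/S$ edges have $t>S$. It remains to count the edges with parameters in
$$\mathcal D=[1/S,S]\times[0,1)\times(\mathbb R/\mathbb Z)^2.$$
Only the rows $j\le S^3$ matter there, since row $S^3$ is nonempty.

Let $\mathcal B_\varepsilon$ consist of

* the points within $\varepsilon$ of $\partial\mathcal D$, and
* the points of $\mathcal D$ at which $\alpha$, or an endpoint of some $I_j$ with $j\le S^3$, is within $\varepsilon$ of an integer.

Take $\varepsilon=S^{-6}$, so that $y_j/|v|^2\le2S^5/Q^2<\varepsilon$. Outside $\mathcal B_\varepsilon$, the function $\chi1_{\mathcal D}$ is locally constant and detects exactly the edges being counted. Integrating first in $\beta$ shows that the integral of $t$ over $\mathcal B_{2\varepsilon}$ is $O(S^5\varepsilon)=O(1/S)$.

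For $\varepsilon\le\alpha\le1-\varepsilon$, the endpoints have derivatives bounded by $S^{O(1)}$. Hence there is a function $0\le\phi\le1$ of complexity $S^{O(1)}$ that equals $1$ on $\mathcal B_\varepsilon$ and vanishes outside $\mathcal B_{2\varepsilon}$. The function $(1-\phi)\chi1_{\mathcal D}$ also has complexity $S^{O(1)}$, and it differs from the true edge indicator by at most $\phi$. Applying Proposition 5 to both functions gives
$$Q^{-2}f_0(I(RB^2))=c_S+O\big(S^{-1}+S^{O(1)}Q^{-\delta_0}\big),\qquad c_S=\frac{12}\pi\int_{\mathcal D}\chi\,t\,dt\,d\theta\,d\alpha\,d\beta.$$

Letting $Q\to\infty$ with $S<S'$ fixed gives $|c_S-c_{S'}|\ll1/S$. Thus $c_S=c+O(1/S)$ for some constant $c$. Taking $S$ to be a small power of $Q$ proves the asymptotic formula with constant $c$. Averaging over $R$ and comparing with [6] gives $c=c_\circ$. ∎

## 3. Grids and paraboloids

From now on $n=d-1$, and points are written $(x,y)\in\mathbb R^n\times\mathbb R$. Projections are to the $x$-coordinate, and $|E|$ denotes the Lebesgue measure of a set $E$.

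A *grid* is a translate of a lattice of covolume one. The group $G=\mathrm{SL}_d(\mathbb R)\ltimes\mathbb R^d$ acts transitively on the space $\mathcal Y$ of grids and preserves a probability measure $m$. The map $\pi$ sending a grid to its underlying lattice is proper. Put
$$a_L(x,y)=(x/L,\,L^ny),\qquad h_\xi(x,y)=(x,\,y+\xi\cdot x).$$

### 3.1. Quoted results

A *cap* of $K$ is its intersection with a closed half-space. Let $K(v)$ be the union of the caps of volume at most $v$.

**(A) Face bound** (Andrews [2] for $k=0$; Bárány–Larman [10] in general). A $d$-dimensional polytope $P$ with vertices in a grid satisfies $f_k(P)\ll_d(\operatorname{vol}P)^{(d-1)/(d+1)}$ for all $k$.

**(B) Flatness** (Khinchin; see [17]). A convex body containing no point of $\mathbb Z^d$ has width $O_d(1)$ with respect to some nonzero integer linear form.

**(C) Cap covering** ([9, 7]; stated in this form in [8, Theorem 4]). For a convex body $K$ and small $v$, there are finitely many caps $D_i$ of volume $\ll_d v$, and pairwise disjoint convex sets $D_i'\subset D_i\cap K(v)$ of volume $\gg_d v$, such that every cap of volume at most $v$ lies in some $D_i$.

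**(D) Floating bodies** ([23]; with continuous weights, [12, §1.1]). For every convex body $K$, the measures $v^{-2/(d+1)}\operatorname{vol}|_{K(v)}$ converge weakly to a constant multiple of $\Omega_K$ as $v\to0$.

**(E) Expanding horospheres** (see [18]). If $\xi$ is uniform in a fixed cube, the law of $a_Lh_\xi\mathbb Z^d$ tends to $\pi_*m$ as $L\to\infty$.

**(F) Ratner's theorem** [21]. An ergodic invariant probability measure on $\mathcal Y$ for a connected unipotent subgroup $W\subset G$ is the invariant measure on a closed orbit of a closed connected subgroup $J\supset W$.

### 3.2. Rigidity

For a positive definite matrix $H$, let $\Pi_H=\{y\ge\frac12Hx\cdot x\}$. This set is preserved by the unipotent group $W_H$ consisting of the maps
$$w^H_s(x,y)=\big(x+s,\ y+Hs\cdot x+\tfrac12Hs\cdot s\big),\qquad s\in\mathbb R^n.$$

**Lemma 6.** *If a probability measure $\mu$ on $\mathcal Y$ is $W_H$-invariant and $\pi_*\mu=\pi_*m$, then $\mu=m$.*

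*Proof.* By Moore's ergodicity theorem, $\pi_*m$ is ergodic for $\{h_\xi\}$. So almost every ergodic component of $\mu$ projects to $\pi_*m$, and we may assume that $\mu$ is ergodic.

Let $J$ be given by (F), with Lie algebra $\mathfrak j$. The image of $J$ in $\mathrm{SL}_d(\mathbb R)$ has an orbit of full measure, so it is the whole group. Hence $\mathfrak j\cap\mathbb R^d$ is an $\mathrm{SL}_d(\mathbb R)$-invariant subspace, and equals $0$ or $\mathbb R^d$.

In the first case, the Levi–Malcev theorem shows that $J$ is conjugate to $\mathrm{SL}_d(\mathbb R)$ by a translation. Then $J$ fixes a point of $\mathbb R^d$. This is impossible, since $w_s^H$ has no fixed point for $s\neq0$. Therefore $J=G$. ∎

### 3.3. Locality

Let $V_r=\{|x|\le r,\ |y|\le r^2\}$ and
$$\rho(\Lambda)=\min\{r>0:\Lambda+V_r=\mathbb R^d\}.$$
The function $\rho$ is finite and upper semicontinuous on $\mathcal Y$. A *lower face* of a convex set is a face cut out by a non-vertical hyperplane that supports the set from below.

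**Lemma 7.** *For each $A\ge1$ there is $M=M(A,d)$ with the following property. Let $\Lambda$ be a grid and $r\ge\max(1,\rho(\Lambda))$. Let $C$ be a closed convex set whose cap $D=C\cap\{y\le Mr^2\}$ satisfies*
$$\{A|x|^2\le y\le Mr^2\}\subset D\subset\{y\ge|x|^2/A\}.\tag{$*$}$$
*Then $P'=\operatorname{conv}(D\cap\Lambda)$ is a $d$-dimensional polytope whose projection contains $\{|x|\le2r\}$. The sets $P=\operatorname{conv}(C\cap\Lambda)$ and $P'$ have the same lower faces meeting $\{|x|\le r\}$, and there are $O_{A,d}(r^n)$ of these.*

*Proof.* Put $M_1=A(3\sqrt n+1)^2+1$ and take $M\ge M_1+4$. Consider the translates of $V_r$ centred at $(3r\epsilon,M_1r^2)$ for $\epsilon\in\{\pm1\}^n$, and at $(0,(M_1+3)r^2)$. They lie in $D$, and each contains a grid point.

The projections of the first $2^n$ points have a convex hull containing $\{|x|\le2r\}$, because its support function at a unit vector $u$ is at least $3r\|u\|_1-r\ge2r$. The last point lies over this ball and is higher than the others. This proves the first assertion.

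Let $y=\ell(x)$ support $P$ or $P'$ from below at a point $p=(x_0,y_0)$ with $|x_0|\le r$. Then $\ell\le(M_1+1)r^2$ on $\{|x|\le2r\}$, while $\ell(x_0)\ge0$. Hence $|\nabla\ell|\le(M_1+1)r$. Any point of $D$ with $y\le\ell(x)$ therefore satisfies
$$y\le(M_1+1)\big(r^2+r\sqrt{Ay}\big).$$
This gives $y\le M_2r^2$, with $M_2$ independent of $M$. Take $M>M_2$.

The convex set $C\cap\{y\le\ell(x)\}$ contains $p$ and misses the hyperplane $y=Mr^2$, so it lies in $D$. Thus $y=\ell(x)$ supports both $P$ and $P'$, and cuts out the same face of each. Finally, $\operatorname{vol}D\ll r^{n+2}$, so (A) gives the count. ∎

### 3.4. The constants

The *centre* of a bounded face $F$ is the average of its vertices. Let $b(F)$ be its projection. Fix a continuous function $\omega\ge0$ on $\mathbb R^n$, supported in the unit ball, with integral $1$. For $k<d$ put
$$Z_k(C,\Lambda)=\sum_F\omega(b(F)),$$
summed over the bounded lower $k$-faces of $\operatorname{conv}(C\cap\Lambda)$. Let $Z_d(C,\Lambda)$ be the height of the lowest point of this hull over $x=0$. Define
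$$c_{d,k}=\int_{\mathcal Y}Z_k(\Pi_{\mathrm{Id}},\Lambda)\,dm(\Lambda),\qquad 0\le k\le d.\tag{7}$$
Finiteness will follow from the proof of Proposition 10.

For $k<d$, invariance under $W_H$ shows that the points $b(F)$ associated with $\Pi_H$ and an $m$-random grid form a stationary point process. Its intensity is $\int Z_k(\Pi_H,\Lambda)\,dm$.

Put $\Delta=(\det H)^{1/(d+1)}$. The map $(x,y)\mapsto(\Delta^{-1/2}H^{1/2}x,\ y/\Delta)$ has determinant one and takes $\Pi_H$ to $\Pi_{\mathrm{Id}}$. It multiplies horizontal volumes by $\Delta$ and divides heights by $\Delta$. Consequently
$$\int_{\mathcal Y}Z_k(\Pi_H,\Lambda)\,dm(\Lambda)=c_{d,k}(\det H)^{1/(d+1)},\qquad0\le k\le d.\tag{8}$$

## 4. A local limit theorem

Let $\mathcal C\subset\mathbb R^d$ be a closed convex set with nonempty interior. Let $U\subset\mathbb R^n$ be an open ball whose closure lies in the interior of the projection of $\mathcal C$. Assume that the lower boundary $f(u)=\min\{y:(u,y)\in\mathcal C\}$ is finite there.

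Call a compact set $E\subset U$ of positive measure *regular* if there is a continuous positive definite matrix function $H$ on $E$ such that
$$f(u+x)=f(u)+\nabla f(u)\cdot x+\tfrac12H(u)x\cdot x+o(|x|^2)\tag{9}$$
as $x\to0$, uniformly for $u\in E$. Fix a regular set $E$. Implied constants may depend on $E$ and $\mathcal C$.

When convex functions converge to a differentiable function, their gradients converge too. So (9) implies
$$\nabla f(u')-\nabla f(u)=H(u)(u'-u)+o(|u'-u|)\tag{10}$$
uniformly for $u,u'\in E$. The gradient is injective on $E$, since otherwise $f$ would be affine on a segment ending in $E$. By compactness, $\nabla f|_E$ is bi-Lipschitz. It therefore pushes Lebesgue measure forward to a measure with bounded, compactly supported density.

Consider any sequence of parameters $(L,T,z)$ with
$$L\to\infty,\qquad\lambda:=T/L^d\ge1,\qquad z\in\mathbb R^d.$$
Put
$$C=\{(Tx,T^2y):(x,y)\in\mathcal C\},\qquad\Lambda=a_L(\mathbb Z^d+z).$$
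For $u\in E$, define $S_u\in G$ by
$$S_u(x,y)=\big(x-Tu,\ y-T^2f(u)-T\nabla f(u)\cdot(x-Tu)\big),$$
and set $C_u=S_uC$ and $\Lambda_u=S_u\Lambda$. Then
$$\pi(\Lambda_u)=a_Lh_{-\lambda\nabla f(u)}\mathbb Z^d.\tag{11}$$

The lower boundary of $C_u$ is the graph of
$$g_u(x)=T^2\big(f(u+x/T)-f(u)\big)-T\nabla f(u)\cdot x.$$
By (9), $g_u(x)\to\frac12H(u)x\cdot x$, locally uniformly in $x$ and uniformly in $u$. By (9) and convexity, there are also constants $A,\varepsilon_0>0$ such that
$$C_u\text{ satisfies }(*)\text{ for all }u\in E\text{ and }1\le r\le\varepsilon_0T.\tag{12}$$

The next lemma rests on the fact that $\rho(\Lambda_u)$ is large only when the slope $\lambda\nabla f(u)$ is close to a rational point with small denominator.

**Lemma 8.** *For large $L$, we have $\rho(\Lambda_u)\le L^{n/2}=o(T)$ on $E$, and*
$$|\{u\in E:\rho(\Lambda_u)>r\}|\ll r^{-d-1}\qquad(r\ge1).$$

*Proof.* Put $\sigma=\lambda\nabla f(u)$. By (11), $\rho(\Lambda_u)\le r$ exactly when every translate of
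$$\{|x|\le Lr,\ |y-\sigma\cdot x|\le r^2L^{-n}\}$$
meets $\mathbb Z^d$. This holds for $r=L^{n/2}$: choose the integer vector $x$ first, and then $y$.

If it fails for some $r\ge1$, then (B) gives a nonzero $(p,q)\in\mathbb Z^n\times\mathbb Z$ with
$$Lr\,|q\sigma-p|+|q|r^2L^{-n}\ll1.$$
For large $L$ this forces $q\neq0$. There are $O(L^n/r^2)$ possible values of $q$. Each confines $\sigma$ modulo $\mathbb Z^n$ to a set of measure $O((Lr)^{-n})$. Since $\lambda\ge1$, the distribution of $\sigma$ modulo $\mathbb Z^n$ has uniformly bounded density. The total measure is thus $O(r^{-n-2})$. ∎

**Lemma 9.** *If $u$ is uniform in $E$, the law of $(u,\Lambda_u)$ tends to the product of the uniform measure on $E$ and $m$.*

*Proof.* The lattice $h_\xi\mathbb Z^d$ is $\mathbb Z^n$-periodic in $\xi$. Hence (E) holds uniformly over cubes whose side length is bounded below: approximate them by unions of cells of a fixed fine rational mesh.

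It follows that (E) holds for $\xi=-\lambda\xi'$ with $\xi'$ uniform in a fixed cube. By approximation in $L^1$, it holds when $\xi'$ has any fixed absolutely continuous law. By (11), $\pi(\Lambda_u)$ therefore equidistributes when $u$ is uniform in any fixed subset of $E$ of positive measure.

Since $\pi$ is proper, the laws of $(u,\Lambda_u)$ are tight. Let $\mu$ be a subsequential limit, and let $\mu_u$ be its conditional measures given $u$. We have shown that $\pi_*\mu_u=\pi_*m$ for almost every $u$.

Fix $s\in\mathbb R^n$. Continuity of translation in $L^1$ gives $|E\,\triangle\,(E-s/T)|\to0$. When $u$ and $u+s/T$ both lie in $E$,
$$S_{u+s/T}S_u^{-1}(x,y)=\big(x-s,\ y-g_u(s)-\nabla g_u(s)\cdot(x-s)\big).$$
By (9) and (10), this element of $G$ tends to $w_{-s}^{H(u)}$, uniformly in $u$. For continuous compactly supported $\Psi$, substituting $u+s/T$ for $u$ thus gives
$$\int_E\Psi(u,\Lambda_u)\,du=\int_E\Psi\big(u,w_{-s}^{H(u)}\Lambda_u\big)\,du+o(1).$$
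So for almost every $u$, the measure $\mu_u$ is invariant under $w_s^{H(u)}$ for all rational $s$, and hence for all $s$. Lemma 6 gives $\mu_u=m$. ∎

Write $Z_k(u)=Z_k(C_u,\Lambda_u)$. For $k<d$ we have
$$Z_k(u)=\sum_F\omega(b(F)-Tu),\tag{13}$$
summed over the bounded lower $k$-faces of $\operatorname{conv}(C\cap\Lambda)$. We use (13) to define $Z_k(u)$ for every $u\in\mathbb R^n$. The measure $Z_k(u)\,du$ is the convolution of
$$T^{-n}\sum_F\delta_{b(F)/T}\tag{14}$$
with an approximate identity. These two sequences of measures therefore have the same vague limits on any open set.

**Proposition 10.** *For $0\le k\le d$ and continuous $\psi$ on $E$,*
$$\int_E\psi(u)Z_k(u)\,du\longrightarrow c_{d,k}\int_E\psi(u)(\det H(u))^{1/(d+1)}\,du.$$

*Proof.* By (12) and Lemma 8, we may apply Lemma 7 with $r=1+\rho(\Lambda_u)$. It gives $Z_k(u)\ll r^{d-1}$ for $k<d$, and $0\le Z_d(u)\ll r^2$. Both exponents are less than $d+1$. By Lemma 8, the functions $Z_k$ are uniformly integrable on $E$.

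Almost every grid avoids a given null set. In view of Lemma 9, the extended continuous mapping theorem and (8), it therefore suffices to prove the following claim.

*If $u_j\to u$ in $E$, $T_j\to\infty$, and $\Gamma_j\to\Gamma$ in $\mathcal Y$, where $\Gamma\cap\partial\Pi_{H(u)}=\emptyset$, then $Z_k(C_{u_j},\Gamma_j)\to Z_k(\Pi_{H(u)},\Gamma)$.*

Choose $r>\max(2,\rho(\Gamma))$ such that $\Gamma$ has no point at height $Mr^2$. Write $\Gamma_j=\gamma_j\Gamma$ with $\gamma_j\to1$ in $G$. For large $j$ we have $\rho(\Gamma_j)\le r$ and
$$\Gamma_j\cap C_{u_j}\cap\{y\le Mr^2\}=\gamma_j\big(\Gamma\cap\Pi_{H(u)}\cap\{y\le Mr^2\}\big).$$
So the polytopes supplied by Lemma 7 are affine images $\gamma_jP'$ of one fixed polytope $P'$. Their faces correspond, and the centres converge.

If a proper face of $P'$ has $|b(F)|\le2$, then $b(F)$ is interior to the projection of $P'$. No facet containing $F$ is then vertical, so for large $j$ the face $\gamma_jF$ is lower exactly when $F$ is. This proves the claim for $k<d$. The lowest height over $x=0$ also converges, which proves it for $k=d$. ∎

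## 5. Proofs of Theorems 2 and 3

### Proof of Theorem 2(a)

Take any sequence $R\to\infty$, with arbitrary translations $z$. Let $\nu_R$ give mass $R^{-\kappa}$ to the centre of each $k$-face of $R^{-1}P_R$. By (A), the total masses are bounded. Pass to a subsequence with weak limit $\nu$. Since $R^{-1}P_R\to K$, the measure $\nu$ is supported on $\partial K$. It suffices to prove that $\nu=c_{d,k}\Omega_K$.

**Step 1: $\nu$ is at most a constant times $\Omega_K$.**

Fix a small $v$ and take the caps $D_i$ from (C). A supporting hyperplane of $R^{-1}P_R$ cuts from $K$ a cap of volume at most $\operatorname{vol}(K\setminus R^{-1}P_R)=o(1)$. So for large $R$, every proper face of $P_R$ lies in some $RD_i$.

Such a face is also a face of $\operatorname{conv}(RD_i\cap(\mathbb Z^d+z))$, which is $d$-dimensional for large $R$. By (A), each $RD_i$ contains $O(v^{(d-1)/(d+1)}R^\kappa)$ faces of $P_R$.

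Let $N\subset\partial K$ be compact, and let $\varepsilon,\varepsilon'>0$. Let $\Sigma_\varepsilon$ be the union of all segments of length $\varepsilon$ in $\partial K$. It is compact, and $\Omega_K(\Sigma_\varepsilon)=0$ because the curvature vanishes on it wherever it exists. Let $N'$ be the union of the closed $3\varepsilon$-neighbourhood of $N$ and the closed $\varepsilon'$-neighbourhood of $\Sigma_\varepsilon$.

A Hausdorff limit of caps whose volumes tend to zero is a convex subset of $\partial K$. If its diameter is at least $2\varepsilon$, it lies in $\Sigma_\varepsilon$. By compactness, for small $v$ every $D_i$ of diameter at least $2\varepsilon$ lies in $N'$.

Hence every $D_i$ meeting the open $\varepsilon$-neighbourhood of $N$ lies in $N'$. The disjoint sets $D_i'$ show that there are $O(v^{-1}\operatorname{vol}(K(v)\cap N'))$ such caps. Letting $R\to\infty$ gives
$$\nu(N)\ll v^{-2/(d+1)}\operatorname{vol}(K(v)\cap N').$$
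Let $v\to0$ and use (D), then let $\varepsilon'\to0$, and finally $\varepsilon\to0$. We obtain $\nu(N)\ll\Omega_K(N)$.

**Step 2: reduction to a graph.**

Almost every point of $\partial K$ has a unique normal. After a signed permutation of the coordinates, such a point lies on the lower boundary $y=f(u)$ of $\mathcal C=K$, over a ball $U$ as in Section 4. By Step 1, it suffices to identify $\nu$ on these graphs.

Take $L=R^{1/(d+1)}$ and $T=L^d$. Then $a_L(RK)=C$ and $T^n=R^\kappa$. Let $\tilde\nu$ be the projection to $U$ of the restriction of $\nu$ to the graph. Over $U$, the lower and upper boundaries of $R^{-1}P_R$ converge uniformly to those of $K$. So the measures (14), and hence $Z_k(u)\,du$, converge vaguely to $\tilde\nu$ on $U$.

By Alexandrov's theorem, $f$ has a second-order expansion almost everywhere, with Hessian $H(u)$. The measure $\Omega_K$ on the graph projects to $(\det H)^{1/(d+1)}du$. By Step 1, $\tilde\nu$ has a density, which vanishes almost everywhere on $\{\det H=0\}$.

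By the theorems of Lusin and Egorov, countably many regular sets cover almost all of $\{\det H>0\}$. It remains to prove the following. If $E$ is regular, $u_0\in E$ is a density point of $E$, and $B$ is a closed ball centred at $u_0$, then
$$\tilde\nu(B)/|B|\longrightarrow c_{d,k}(\det H(u_0))^{1/(d+1)}\quad\text{as }B\text{ shrinks to }u_0.\tag{15}$$

**Step 3: proof of (15).**

We have $\tilde\nu(B)=\lim\int_BZ_k(u)\,du$. Proposition 10, applied to the regular set $B\cap E$, evaluates the contribution of $B\cap E$. To bound the rest, define
$$r(u)=\inf_{u'\in E}\big(1+\rho(\Lambda_{u'})+T|u-u'|\big).$$
This function is $T$-Lipschitz, and $r(u)\le1+\rho(\Lambda_u)$ on $E$. By Lemma 8, $r(u)\le T(\operatorname{rad}B+o(1))$ on $B$. Take $B$ small enough that $6r(u)\le\varepsilon_0T$ there for large $T$.

For $u\in B$, choose $u'\in E$ attaining the infimum within a factor $2$. Apply Lemma 7 to $(C_{u'},\Lambda_{u'})$ with radius $6r(u)$. It shows that $O(r(u)^n)$ lower faces satisfy $|b(F)-Tu|\le4r(u)$. Let $B_u$ be the ball of radius $r(u)/(2T)$ about $u$. Then (13) gives
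$$Z_k(u)\ll r(u)^n,\qquad\int_{5B_u}Z_k\ll|B_u|,\tag{16}$$
with constants independent of $B$.

Fix $\tau>2$. By (16), the points of $B\setminus E$ with $r(u)\le\tau$ contribute $O(\tau^n|B\setminus E|)$.

By Vitali's covering lemma, the set $\{u\in B:r(u)>\tau\}$ is covered by balls $5B_{u_i}$, where the $u_i$ belong to this set and the $B_{u_i}$ are disjoint. These disjoint balls lie in $2B$, and $r>\tau/2$ on them. By (16), the set contributes at most a constant times
$$|\{u\in2B:r(u)>\tau/2\}|\le|2B\setminus E|+|\{u\in2B\cap E:\rho(\Lambda_u)\ge\tau/2-1\}|.$$
By Lemma 9 and the upper semicontinuity of $\rho$, the last term has upper limit at most $|2B|\,m(\rho\ge\tau/2-1)$. Altogether,
$$\tilde\nu(B)=c_{d,k}\int_{B\cap E}(\det H)^{1/(d+1)}du+O\Big(\tau^n|2B\setminus E|+|B|\,m(\rho\ge\tau/2-1)\Big).$$
Divide by $|B|$, shrink $B$, and then let $\tau\to\infty$. This proves (15), and hence $\nu=c_{d,k}\Omega_K$.

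The translations were arbitrary, so the convergence is uniform in $z$. Finally, $c_{d,k}>0$ by the lower bound of Bárány and Larman [10] for the ball. ∎

### Proof of Theorem 2(b)

Now finitely many graphs as in Step 2 cover $\partial K$, and every closed ball in $U$ is regular. Consider the measure $R^{d-\kappa}\operatorname{vol}$ restricted to $K\setminus R^{-1}P_R$. Its support approaches $\partial K$.

Since $a_L$ preserves volume and $T^n=R^\kappa$, the part of this measure between the graph and the lower boundary of $R^{-1}P_R$ projects to $Z_d(u)\,du$. By Proposition 10 and a partition of unity, the measure converges weakly to $c_{d,d}\Omega_K$.

We have $c_{d,d}>0$ because $Z_d(\Pi_{\mathrm{Id}},\Lambda)>0$ whenever $0\notin\Lambda$. ∎

### Proof of Theorem 3

Apply Section 4 with $d=2$, $\mathcal C=\mathcal H_1$, $f(u)=1/u$ and $E=[1/4,2]$. For
$$N^{1/3}\log\log N\le X\le N^{1/2},$$
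put $T=N^{1/3}$ and $L=X/N^{1/3}$. Then $L\to\infty$, $T\ge L^2$ and $a_L\mathcal H_N=C$. Every vertex of $I(\mathcal H_N)$ is a lower face, and a vertex with abscissa $x$ corresponds to $u=x/X$.

By Proposition 10 and (14), the number of vertices with $X/2<x\le X$ is
$$\Big(c_{2,0}\int_{1/2}^1(2u^{-3})^{1/3}du+o(1)\Big)N^{1/3}=\big(2^{1/3}c_{2,0}\log2+o(1)\big)N^{1/3}.$$
This is uniform in $X$, because Section 4 allows any sequence of parameters.

There are $(1+o(1))\log N/(6\log2)$ dyadic blocks in the stated range. Each vertical line contains at most one vertex, so smaller abscissae contribute $O(N^{1/3}\log\log N)$. The number of vertices with $x\le\sqrt N$ is therefore
$$\big(2^{1/3}c_{2,0}/6+o(1)\big)N^{1/3}\log N.$$

By symmetry, the same holds for $y\le\sqrt N$. At most one vertex satisfies both inequalities. At most one satisfies neither, namely the point with both coordinates $\lfloor\sqrt N\rfloor+1$. Finally, Theorems 1 and 2 for the disc give $c_{2,0}=c_\circ/2\pi$, and the formula follows. ∎

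## References

1. D. Alcántara, M. Blanco, F. Criado, F. Santos, *On the convex hull of integer points above the hyperbola*, arXiv:2501.19193.
2. G. E. Andrews, *A lower bound for the volume of strictly convex bodies with many boundary lattice points*, Trans. Amer. Math. Soc. 106 (1963).
3. M. Balazard, B. Martin, *Démonstration d'une conjecture de Kruyswijk et Meijer sur le plus petit dénominateur des nombres rationnels d'un intervalle*, arXiv, March 2023.
4. A. Balog, I. Bárány, *On the convex hull of the integer points in a disc*, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 6 (1991).
5. A. Balog, I. Bárány, *The integer hull of the set $\{(x,y)\in\mathbb R^2:xy\ge N\}$*, arXiv:2602.06897.
6. A. Balog, J.-M. Deshouillers, *On some convex lattice polytopes*, in Number Theory in Progress, de Gruyter, 1999.
7. I. Bárány, *Intrinsic volumes and $f$-vectors of random polytopes*, Math. Ann. 285 (1989).
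8. I. Bárány, F. Fodor, V. Vígh, *Intrinsic volumes of inscribed random polytopes in smooth convex bodies*, arXiv:0906.0309.
9. I. Bárány, D. G. Larman, *Convex bodies, economic cap coverings, random polytopes*, Mathematika 35 (1988).
10. I. Bárány, D. G. Larman, *The convex hull of the integer points in a large ball*, Math. Ann. 312 (1998).
11. I. Bárány, J. Matoušek, *The randomized integer convex hull*, Discrete Comput. Geom. 33 (2005).
12. F. Besau, M. Ludwig, E. M. Werner, *Weighted floating bodies and polytopal approximation*, Trans. Amer. Math. Soc. 370 (2018); arXiv:1611.04132.
13. P. Calka, T. Schreiber, J. E. Yukich, *Brownian limits, local limits and variance asymptotics for convex hulls in the ball*, Ann. Probab. 41 (2013).
14. N. D. Elkies, C. T. McMullen, *Gaps in $\sqrt n$ mod 1 and ergodic theory*, Duke Math. J. 123 (2004).
15. É. Fouvry, E. Kowalski, P. Michel, *An inverse theorem for Gowers norms of trace functions over $\mathbb F_p$*, Math. Proc. Cambridge Philos. Soc. 155 (2013).
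16. M. N. Huxley, *The convex hull of the lattice points inside a curve*, Period. Math. Hungar. 68 (2014).
17. R. Kannan, L. Lovász, *Covering minima and lattice-point-free convex bodies*, Ann. of Math. 128 (1988).
18. D. Y. Kleinbock, G. A. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).
19. J. Marklof, *Smallest denominators*, Bull. London Math. Soc. 56 (2024).
20. C. J. Moreno, O. Moreno, *Exponential sums and Goppa codes: I*, Proc. Amer. Math. Soc. 111 (1991).
21. M. Ratner, *On Raghunathan's measure conjecture*, Ann. of Math. 134 (1991).
22. C. Schütt, *Random polytopes and affine surface area*, Math. Nachr. 170 (1994).
23. C. Schütt, E. Werner, *The convex floating body*, Math. Scand. 66 (1990).
24. E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford University Press, 1986.
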